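\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbb M}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\var}{var}

\title{Efficiency bounds for functionals of rough volatility\\ and rough regression curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines the asymptotic minimax risk for averages of a smooth function of an unknown curve of $D$ variables, whose H\"older exponent $\alpha$ may be arbitrarily small. Classical efficiency theory covers the range $\alpha>D/4$. We prove that for $0<\alpha\le D/2$ the Cram\'er--Rao bound has to be replaced by the Bhattacharyya bound of order $\lfloor D/(2\alpha)\rfloor$, and that this bound is attained by an average of local $U$-statistics. The efficient variance is therefore a step function of the roughness. We also obtain a criterion for the existence of $\sqrt n$-consistent estimators. Applications to rough volatility and to regression models conclude the paper.
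\end{abstract}

\noindent\emph{AMS subject classifications.} Primary 62G20, 62C20; secondary 62G08, 62M09, 60F05.\\
\emph{Key words.} Bhattacharyya bound, high frequency data, rough volatility, semiparametric efficiency, $U$-statistics.

\section{Introduction}

Semiparametric theory assigns an information bound to every pathwise differentiable functional; we refer to \cite{BKRW} for a systematic account. It has been known since the work of Ritov and Bickel \cite{RB} that the bound need not be attainable. For integral functionals of a function of $D$ variables with H\"older exponent $\alpha$, the dividing line is $\alpha=D/4$. Efficient estimators exist above this line. Below it, the rate $\sqrt n$ is lost in the white noise model \cite{INK,Nem}, in density estimation \cite{BR,BM} and in missing data problems \cite{RLTV,RTLV}. In many other models, however, the rate survives. If $Y_i=\theta(X_i)+\varepsilon_i$ with standard normal errors, then $n^{-1}\sum_iY_i^2-1$ estimates $\E[\theta(X_1)^2]$ at rate $\sqrt n$ for every $\alpha$, with a variance that exceeds the information bound by $2$. To our knowledge, the best possible variance in this situation has remained unknown.

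The question arises in two active areas. Estimating equations that are orthogonal to the nuisance parameter to higher order \cite{WL,MSZ,BJW} tolerate slowly converging nuisance estimators. They usually have a larger variance than the efficient score, and one would like to know how much of this loss is unavoidable. In high frequency statistics, Jacod and Rosenbaum \cite{JR} estimate $\int g(c_s)\,ds$, where $c$ is the spot variance, with asymptotic variance $2\int c_s^2g'(c_s)^2\,ds$. Matching lower bounds appear in \cite{CDG,RSW}, and long memory volatility is treated in \cite{LL}. Empirical work suggests that volatility has a H\"older exponent near $0.1$ \cite{GJR}, which is far below $1/4$.

Our lower bound combines priors with prescribed moments, used in \cite{LNS,CL} to obtain rates, with the passage from incidental parameters to mixtures; see, for example, \cite{BK}. Our estimator starts from the projections of Bhattacharyya \cite{Bha}, whose higher order orthogonality is exploited in \cite{WL,BJW}. We evaluate their Taylor polynomials at independent estimators, as in \cite{INK,Nem,KL}, and we undersmooth these estimators, as in \cite{NR}. The new point is that the two constructions can be made to meet, including the constant.

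In this paper we consider a smooth family of densities $(p_\vt)$ and responses $Y_1,\dots,Y_n$ which, given design points $X_1,\dots,X_n\in[0,1]^D$, are independent with densities $p_{\theta(X_i)}$. The curve $\theta$ is unknown, and the aim is to estimate the average $\Gamma$ of $g(\theta)$ over the design distribution. To describe the results, let $\vt$ be scalar and $0<\alpha\le D/2$. Put
\[
K=\Bigl\lfloor\frac D{2\alpha}\Bigr\rfloor,\qquad
J(\vt)=\Bigl(\int\frac{\partial^kp_\vt\,\partial^{k'}p_\vt}{p_\vt}\Bigr)_{1\le k,k'\le K},\qquad
G(\vt)=\bigl(g^{(k)}(\vt)\bigr)_{1\le k\le K}.
\]
Then $V=G^\top J^{-1}G$ is the Bhattacharyya bound of order $K$. Our first result is a local asymptotic minimax bound with variance
\[
\Sigma=\E\bigl[V(\theta(X_1))\bigr]+\var\bigl[g(\theta(X_1))\bigr],
\]
where the second term is absent for a fixed design. The second result is an estimator $T_n$ that satisfies
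\[
\sqrt n\,(T_n-\Gamma)\stackrel d\longrightarrow\mathcal N(0,\Sigma)
\]
uniformly over H\"older balls. Both results hold for vector parameters whose components have different exponents, and $J$ may be singular. In that case $V$ can be infinite, and then the rate $\sqrt n$ is lost. The threshold $D/4$ for binary responses arises in this way.

For a volatility path with exponent $H\le1/2$ the efficient variance is
\begin{equation}\label{stair}
\sum_{k=1}^{\lfloor1/(2H)\rfloor}\frac{4^k}{(2k)!}\int_0^1c_s^{2k}\,g^{(k)}(c_s)^2\,ds,
\end{equation}
whose first term is the variance in \cite{JR}. Here the volatility is independent of the driving Brownian motion, and the estimand is the Riemann sum of $g$ at the averages of $c$ between observations. For $H>1/4$ this sum can be replaced by $\int g(c_s)\,ds$. For $H<1/4$ the law of the data does not determine the integral to precision $n^{-1/2}$.

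Section~\ref{sec:prelim} contains the assumptions. We prove the lower bound in Section~\ref{sec:lower} and the matching central limit theorem in Section~\ref{sec:clt}. A feasible version follows in Section~\ref{sec:var}. Section~\ref{sec:appl} treats rough volatility, betas and correlations, and regression models. Two technical estimates are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Let $\Theta\subset\R^q$ be open and convex, and let $g\in C^\infty(\Theta)$. Let $(p_\vt)_{\vt\in\Theta}$ be strictly positive probability densities with respect to a $\sigma$-finite measure $\nu$, infinitely differentiable in $\vt$. For a multi-index $k\in\mathbb N_0^q$ we write $\partial^k$ for the derivative in the parameter, and we set $\ell_k(\vt,y):=\partial^kp_\vt(y)/p_\vt(y)$. The following conditions are assumed throughout.

\begin{itemize}
\item[(A1)] For all $k,k'\in\mathbb N_0^q$, the function $(\vt,\vt')\mapsto\int\partial^kp_\vt\,\partial^{k'}p_\vt/p_{\vt'}\,d\nu$ is finite and continuous on a neighborhood of the diagonal of $\Theta\times\Theta$.
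\item[(A2)] There is a statistic $S$ with $\E_\vt[S(Y)]=\vt$. For every compact $\cK\subset\Theta$, every $k$ and every $r\ge1$,
\[
\sup_{\vt,\vt'\in\cK}\E_{\vt'}\bigl[|S(Y)|^r+|\ell_k(\vt,Y)|^r\bigr]<\infty.
\]
\end{itemize}
Both conditions hold for every regular minimal exponential family in its mean parametrization. Indeed, $\ell_k$ is then a polynomial in the sufficient statistic $S$ with smooth coefficients, and $p_\vt^2/p_{\vt'}$ is a multiple of a member of the family when $\vt'$ is close to $\vt$.

We consider two designs, each with its own estimand.
\begin{itemize}
\item[(R)] The $X_i$ are i.i.d.\ with an unknown density $f$ on $[0,1]^D$, and $\Gamma:=\int g(\theta(x))f(x)\,dx$.
\item[(F)] $D=1$, $X_i=(i-\frac12)/n$ and $\Gamma:=n^{-1}\sum_ig(\theta(X_i))$. In this case we put $f\equiv1$.
\end{itemize}
Fix $\alpha=(\alpha_1,\dots,\alpha_q)\in(0,D/2]^q$. We denote by $\|\cdot\|_{\alpha_l}$ the H\"older norm, formed with derivatives up to order $\lceil\alpha_l\rceil-1$. For a compact convex set $\cK\subset\Theta$ and $L\ge1$, the class $\mathcal P(\cK,L)$ consists of all pairs $(\theta,f)$ with
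\[
\theta=(\theta^1,\dots,\theta^q)\colon[0,1]^D\to\cK,\qquad\max_l\|\theta^l\|_{\alpha_l}\le L,\qquad L^{-1}\le f\le L.
\]
The exponents enter our results through the index set
\[
\cA:=\{k\in\mathbb N_0^q\colon 0<k\cdot\alpha\le D/2\},\qquad K:=\max_{k\in\cA}|k|=\Bigl\lfloor\frac D{2\min_l\alpha_l}\Bigr\rfloor.
\]
The set $\cA$ contains the unit vectors $e_1,\dots,e_q$. We call $\alpha$ \emph{critical} if $k\cdot\alpha=D/2$ for some $k\in\cA$. Define
\[
J(\vt):=\bigl(\E_\vt[\ell_k(\vt,Y)\ell_{k'}(\vt,Y)]\bigr)_{k,k'\in\cA},\qquad G(\vt):=\bigl(\partial^kg(\vt)\bigr)_{k\in\cA}
\]
and
\begin{equation}\label{V}
V(\vt):=\lim_{\lambda\downarrow0}G(\vt)^\top\bigl(J(\vt)+\lambda I\bigr)^{-1}G(\vt)\in[0,\infty].
\end{equation}
The limit is increasing. It equals $G^\top J^+G$, with $J^+$ the Moore--Penrose inverse, if $G$ lies in the range of $J$, and it is infinite otherwise. Finally, set
\[
\Sigma(\theta,f):=\int V(\theta(x))f(x)\,dx+\tau^2,
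\]
where $\tau^2:=\var[g(\theta(X_1))]$ under (R) and $\tau^2:=0$ under (F). The letter $C$ stands for constants that do not depend on $n$, and $\xi$ is a standard normal variable.

Since $\partial^{e_l}\ell_k=\ell_{k+e_l}-\ell_k\ell_{e_l}$, condition (A2) also bounds the moments of all derivatives of $\ell_k$. This justifies differentiation under the integral sign below, because the supremum of a smooth function over a ball is bounded by integrals of finitely many of its derivatives. In particular, $\E_\vt[\ell_k(\vt,Y)]=0$ for $k\ne0$.

\begin{remark}\label{rem:V}
Two observations help to compute $V$.

(i) The kernel of $J(\vt)$ consists of the linear relations among the functions $\partial^kp_\vt$, $k\in\cA$. Hence $V(\vt)$ is finite if and only if all these relations are also satisfied by the numbers $\partial^kg(\vt)$.

(ii) Let $\varphi$ be a linear combination of $1$ and $\ell_k(\vt,\cdot)$, $k\in\cA$. If the derivatives of $\vt'\mapsto\E_{\vt'}[\varphi(Y)]$ with indices in $\cA$ agree at $\vt$ with those of $g$, then $V(\vt)=\var_\vt[\varphi(Y)]$. Indeed, the coefficients $a$ of $\varphi$ solve $Ja=G$.
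\end{remark}

\section{Lower bound}\label{sec:lower}

Fix a pair $(\theta_0,f_0)$ in one of the classes $\mathcal P(\cK,L_0)$. For $L,\varepsilon>0$, let $\mathcal U(L,\varepsilon)$ be the set of all pairs $(\theta,f)$ such that $\theta$ takes values in $\Theta$ and
\[
\max_l\|\theta^l-\theta_0^l\|_{\alpha_l}\le L,\qquad\|\theta-\theta_0\|_\infty+\|f-f_0\|_\infty\le\varepsilon.
\]
For a continuous nondecreasing loss $w\colon[0,\infty)\to[0,\infty)$, the local minimax risk is
\[
\mathcal R_n(L,\varepsilon):=\inf_{T}\sup_{(\theta,f)\in\mathcal U(L,\varepsilon)}\E_{\theta,f}\bigl[w(\sqrt n\,|T-\Gamma|)\bigr],
\]
where the infimum runs over all estimators. We put $w(\infty):=\sup w$.

We use the H\'ajek--Le Cam theorem in the following form; see \cite{VW}, Theorem~3.11.5. Suppose that probability measures $\MM_{n,t}$, $t\in\R$, satisfy, under $\MM_{n,0}$ and for each fixed $t$,
\begin{equation}\label{LAN}
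\log\frac{d\MM_{n,t}}{d\MM_{n,0}}=t\Delta_n-\frac{t^2}2\sigma^2+o_\PP(1),\qquad\Delta_n\stackrel d\longrightarrow\mathcal N(0,\sigma^2),
\end{equation}
with $\sigma^2>0$. Then every sequence of statistics $\zeta_n$ satisfies
\begin{equation}\label{HLC}
\sup_{F\subset\R\text{ finite}}\ \liminf_{n\to\infty}\ \max_{t\in F}\ \E_{\MM_{n,t}}\bigl[w(|\zeta_n-t\sigma^2|)\bigr]\ge\E[w(\sigma|\xi|)].
\end{equation}

\begin{theorem}\label{th:lower}
Let $\Sigma_0:=\Sigma(\theta_0,f_0)\in[0,\infty]$ and $\varepsilon>0$. If $\alpha$ is not critical, then for every $L>0$,
\begin{equation}\label{lower}
\liminf_{n\to\infty}\mathcal R_n(L,\varepsilon)\ge\E\bigl[w(\sqrt{\Sigma_0}\,|\xi|)\bigr].
\end{equation}
If $\alpha$ is critical, then \eqref{lower} holds after letting $L\to\infty$ on the left-hand side.
\end{theorem}

\begin{proof}
We may assume that $\Sigma_0>0$. By monotone convergence we may also assume that $w$ is bounded, and hence uniformly continuous. Put $L_n:=L$ in the noncritical case. In the critical case let $L_n\to\infty$ be arbitrary. By a diagonal argument it suffices to bound $\liminf_n\mathcal R_n(L_n,\varepsilon)$. We proceed in five steps.

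(i) \emph{The direction.} For $\lambda>0$ define the continuous function
\[
a(x):=\bigl(J(\theta_0(x))+\lambda I\bigr)^{-1}G(\theta_0(x))\in\R^\cA,
\]
and set $\sigma^2:=\int a^\top G(\theta_0)f_0\,dx+\tau^2$, where $\tau^2$ is computed at $(\theta_0,f_0)$. By \eqref{V}, $\sigma^2$ increases to $\Sigma_0$ as $\lambda\downarrow0$. It is therefore enough to obtain the bound $\E[w(\sigma|\xi|)]$ for a fixed $\lambda$ with $\sigma^2>0$. Note that
\begin{equation}\label{aJa}
\int a^\top J(\theta_0)a\,f_0\,dx\le\sigma^2-\tau^2.
\end{equation}

(ii) \emph{The priors.} Let $\omega_n:=1/\log n$ in the noncritical case and $\omega_n:=\min(L_n^{1/2},\log n)$ in the critical case. Put $\delta_l:=\omega_nn^{-\alpha_l/D}$. The definitions of $\cA$ and $K$ give
\begin{equation}\label{delta}
\sqrt n\,\delta^k\to\infty\quad(k\in\cA),\qquad\sqrt n\,|\delta|^{K+1}\to0,\qquad L_n/\omega_n\to\infty.
\end{equation}
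Partition $[0,1]^D$ into cubes $Q$ with side $\rho_n$ and centers $x_Q$. Under (F) we take $\rho_n=1/n$, and under (R) we let $n\rho_n^D\to0$. Let $\eta_n\to0$. Choose smooth functions $0\le b_Q\le1$, supported in the interior of $Q$ and equal to one on the concentric cube with side $(1-\eta_n)\rho_n$, whose derivatives of order $r$ are $O((\eta_n\rho_n)^{-r})$. For $U_Q\in[-1,1]^q$ set
\begin{equation}\label{prior}
\theta:=\theta_0+\sum_Q(\delta\circ U_Q)\,b_Q,
\end{equation}
where $\circ$ denotes the componentwise product. Then
\[
\|\theta^l-\theta_0^l\|_{\alpha_l}\le C\omega_n\bigl(\eta_n\,n^{1/D}\rho_n\bigr)^{-\alpha_l}.
\]
We let $\eta_n$, and under (R) also $n\rho_n^D$, tend to zero so slowly that the right-hand side is $o(L_n)$.

Let $U$ be uniform on $[-1,1]^q$. Since monomials are linearly independent, there are polynomials $\pi_k$, $k\in\cA$, with $\E[\pi_k(U)U^{k'}]=k!\,\mathbf 1_{\{k'=k\}}$ for all $|k'|\le K$. Define
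\[
\pi_Q:=\sum_{k\in\cA}a_k(x_Q)\,\delta^{-k}\pi_k.
\]
Then $\E[\pi_Q(U)]=0$, and \eqref{delta} implies
\begin{equation}\label{small}
\max_Q\|\pi_Q\|_\infty=o(\sqrt n).
\end{equation}
Taylor's formula with integral remainder, together with \eqref{delta} and \eqref{small}, shows that every smooth function $\Phi$ satisfies
\begin{equation}\label{taylor}
\Bigl|\E[\pi_Q(U)\Phi(\delta\circ U)]-\sum_{k\in\cA}a_k(x_Q)\partial^k\Phi(0)\Bigr|\le o(1)\max_{|k|=K+1}\sup_{|u|\le|\delta|}|\partial^k\Phi(u)|,
\end{equation}
where the factor $o(1)$ depends neither on $Q$ nor on $\Phi$. By Minkowski's inequality the same bound holds when $\Phi(u)$ is a function of a further variable and $|\cdot|$ is an $L^2$-norm in that variable.

Fix $t\in\R$. Let the $U_Q$ be independent, with densities $1+tn^{-1/2}\pi_Q$ relative to the law of $U$. Take the design density $f_t:=(1+tn^{-1/2}\chi)f_0$, where
\[
\chi:=g(\theta_0)-\int g(\theta_0)f_0\,dx\quad\text{under (R)},\qquad\chi:=0\quad\text{under (F)}.
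\]
For large $n$ this defines a prior that is concentrated on $\mathcal U(L_n,\varepsilon)$. We write $\E_t$ for expectations under this prior.

(iii) \emph{The estimand.} For $x\in Q$, apply \eqref{taylor} to $\Phi(u)=g(\theta_0(x)+b_Q(x)u)$. Uniformly in $x$,
\[
\E_t[g(\theta(x))]=\E_0[g(\theta(x))]+\frac t{\sqrt n}\Bigl(\sum_{k\in\cA}a_k(x_Q)b_Q(x)^{|k|}\partial^kg(\theta_0(x))+o(1)\Bigr),
\]
and $\E_0[g(\theta(x))]=g(\theta_0(x))+o(1)$. We integrate against $f_t$ under (R) and average over the design under (F). As $\eta_n\to0$ and $\int g(\theta_0)\chi f_0\,dx=\tau^2$, we get
\[
\E_t[\Gamma]=\E_0[\Gamma]+tn^{-1/2}(\sigma^2+o(1)).
\]
The cubes contribute independently to $\Gamma$, so its prior variance is $O(|\delta|^2\rho_n^D)=o(1/n)$. Hence, under the prior with index $t$,
\begin{equation}\label{estimand}
\sqrt n\,(\Gamma-\E_0[\Gamma])\stackrel\PP\longrightarrow t\sigma^2.
\end{equation}

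(iv) \emph{The likelihood.} Write $\mathbf X=(X_1,\dots,X_n)$. Given $\mathbf X$, responses in different cubes are independent under each prior. The likelihood ratio between the marginal laws of the data at $t$ and at $0$ is therefore
\[
\prod_i\Bigl(1+\frac t{\sqrt n}\chi(X_i)\Bigr)\prod_Q\Bigl(1+\frac t{\sqrt n}s_Q\Bigr),\qquad
s_Q:=\E_0\bigl[\pi_Q(U_Q)\mid\mathbf X,(Y_i)_{X_i\in Q}\bigr].
\]
Let now $t=0$ be the true index. Given $\mathbf X$, the $s_Q$ are independent and centered, and they are uniformly $o(\sqrt n)$ by \eqref{small}. In Section~\ref{sec:info} we will prove that
\begin{equation}\label{info}
I_n:=\frac1n\sum_Q\E_0[s_Q^2\mid\mathbf X]\le\sigma^2-\tau^2+o_\PP(1).
\end{equation}
Put $v_n:=(\sigma^2-\tau^2-I_n)^+$, so that $I_n+v_n\to\sigma^2-\tau^2$ in probability. We add an observation $\xi_n$ which, given $\mathbf X$, has law $\mathcal N(t\sqrt{v_n},1)$ and is independent of everything else. Let $\MM_{n,t}$ be the law of the enlarged data.

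The conditional variance of $n^{-1}\sum_Qs_Q^2$ is at most $o(1)I_n$, so this sum equals $I_n+o_\PP(1)$. Moreover, $n^{-1}\sum_i\chi(X_i)^2\to\tau^2$ in probability. A second order expansion of the logarithm now gives the first part of \eqref{LAN}, with
\[
\Delta_n=\frac1{\sqrt n}\sum_i\chi(X_i)+\Bigl(\frac1{\sqrt n}\sum_Qs_Q+\sqrt{v_n}\,\xi_n\Bigr).
\]
The first term converges in law to $\mathcal N(0,\tau^2)$. By Lindeberg's theorem, the conditional law of the bracket given $\mathbf X$ converges in probability to $\mathcal N(0,\sigma^2-\tau^2)$. Thus \eqref{LAN} holds.

(v) \emph{Conclusion.} For any estimator $T$, the maximal risk over $\mathcal U(L_n,\varepsilon)$ dominates the Bayes risk under each of our priors. By \eqref{estimand} and the uniform continuity of $w$, this Bayes risk equals
\[
\E_{\MM_{n,t}}\bigl[w(|\zeta_n-t\sigma^2|)\bigr]+o(1),\qquad\zeta_n:=\sqrt n\,(T-\E_0[\Gamma]).
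\]
An application of \eqref{HLC} finishes the proof.
\end{proof}

\begin{remark}
The proof explains the set $\cA$. The curve can vary freely by about $\delta_l\approx n^{-\alpha_l/D}$ between neighboring design points. The $k$th moment of these variations can be moved on the scale $n^{-1/2}$ when $k\cdot\alpha\le D/2$. Each such moment acts as an additional local parameter, with score proportional to $\ell_k$.
\end{remark}

\section{Central limit theorem}\label{sec:clt}

In this section we construct an estimator that attains the bound, under the following condition.
\begin{itemize}
\item[(B)] The matrix $J$ has constant rank on $\Theta$, and $V$ is finite on $\Theta$.
\end{itemize}

\subsection{Orthogonality and polar forms}

Under (B) the function $J^+G$ is smooth, and we define
\[
\psi(\vt,y):=g(\vt)+\sum_{k\in\cA}(J^+G)_k(\vt)\,\ell_k(\vt,y),\qquad\bar\psi_\vt(z):=\E_\vt[\psi(z,Y)].
\]
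Then $\var_\vt[\psi(\vt,Y)]=V(\vt)$. The next lemma is the higher order orthogonality used in \cite{WL,BJW}, stated for the index set $\cA$.

\begin{lemma}\label{lem:orth}
We have $\bar\psi_\vt(\vt)=g(\vt)$ and $(\partial^k\bar\psi_\vt)(\vt)=0$ for all $k\in\cA$.
\end{lemma}

\begin{proof}
The function $F(z,\vt):=\bar\psi_\vt(z)-g(\vt)$ is smooth and vanishes on the diagonal $z=\vt$. For $k\in\cA$, the value of $\partial_\vt^kF$ on the diagonal is $(JJ^+G)_k-G_k=0$. Expand $\partial_z^k=((\partial_z+\partial_\vt)-\partial_\vt)^k$. This writes $\partial_z^kF$ as a combination of derivatives along the diagonal of the functions $\partial_\vt^{k'}F$ with $k'\le k$. All such $k'$ belong to $\cA\cup\{0\}$, so every term vanishes on the diagonal.
\end{proof}

Let $P$ be a polynomial on $\R^q$ of degree at most $R$. For $v,z_1,\dots,z_R\in\R^q$, its polar form is
\begin{equation}\label{polar}
P[z_1,\dots,z_R]:=\sum_{r=0}^R\frac1{r!}\binom Rr^{-1}\sum_{1\le j_1<\dots<j_r\le R}P^{(r)}(v)(z_{j_1}-v,\dots,z_{j_r}-v),
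\end{equation}
where $P^{(r)}(v)$ is the $r$th derivative, viewed as an $r$-linear form. If the $z_j$ are i.i.d.\ with mean $v$, then \eqref{polar} is the $U$-statistic that estimates $P(v)$ without bias \cite{Hoe}, written in its Hoeffding decomposition. We will need the following classical fact.

\begin{lemma}\label{lem:polar}
The right-hand side of \eqref{polar} does not depend on $v$.
\end{lemma}

\begin{proof}
For each $v$ it is symmetric in $z_1,\dots,z_R$ and affine in each argument, and it equals $P(z)$ when all arguments equal $z$. The difference of two such functions has the form $\sum_r\sum_{j_1<\dots<j_r}F_r(z_{j_1},\dots,z_{j_r})$ with symmetric $r$-linear forms $F_r$. It vanishes on the diagonal, so $F_r(z,\dots,z)=0$ for all $r$ and $z$. Polarization gives $F_r=0$.
\end{proof}

\subsection{The efficient estimator}

Fix a class $\mathcal P=\mathcal P(\cK,L)$. Let $\alpha_*:=\min_l\alpha_l$, and let $\alpha^*$ be the smallest value of $k\cdot\alpha$ that exceeds $D/2$. Choose $\gamma$ and an integer $R\ge1$ with
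\[
0<\gamma<\min\Bigl(1-\frac D{2\alpha^*},\ \frac{2\alpha_*}{2\alpha_*+D}\Bigr),\qquad(R+1)\gamma>1.
\]
Partition $[0,1]^D$ into cubes with side $h:=1/\lceil n^{(1-\gamma)/D}\rceil$, which we call cells, and put $m:=nh^D\sim n^\gamma$. Then
\begin{equation}\label{tuning}
h^{\alpha^*}=o(n^{-1/2}),\qquad h^{\alpha_*}=o(m^{-1/2}),\qquad m^{-(R+1)/2}=o(n^{-1/2}).
\end{equation}
We split the sample into $R+2$ folds, according to the residue $s$ of $i$ modulo $R+2$. On each cell, let $\hat\theta_s$ be the least squares polynomial of degree at most $\lceil\max_l\alpha_l\rceil-1$ fitted to the pairs $(X_i,S(Y_i))$ of fold $s$ in that cell. Under (F) it is a local average.

In Section~\ref{sec:smoother} we define an event $\Omega_n$, depending only on $\mathbf X$, with $\PP(\Omega_n^c)\le Cne^{-m/C}$. On this event each cell contains at most $Cm$ design points, all fits are unique, and
\begin{equation}\label{smoother}
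\bigl|\E[\hat\theta_s^l(x)\mid\mathbf X]-\theta^l(x)\bigr|\le Ch^{\alpha_l},\qquad
\E\bigl[|\hat\theta_s(x)-\theta(x)|^r\mid\mathbf X\bigr]\le C_rm^{-r/2}
\end{equation}
for all $r\ge2$, uniformly in $x$ and over $\mathcal P$.

Let $i$ belong to fold $s$. Denote by $v_i$ the point of $\cK$ nearest to $\hat\theta_{s-1}(X_i)$, and put $z_{ij}:=\hat\theta_{s+j}(X_i)$ for $1\le j\le R$. Let $P_i$ be the Taylor polynomial of degree $R$ of $\psi(\cdot,Y_i)$ at $v_i$. Our estimator is
\begin{equation}\label{Tn}
T_n:=\frac1n\sum_{i=1}^nP_i[z_{i1},\dots,z_{iR}]\quad\text{on }\Omega_n,\qquad T_n:=0\quad\text{on }\Omega_n^c.
\end{equation}
Given $\mathbf X$, the variables $Y_i,v_i,z_{i1},\dots,z_{iR}$ are independent, because they come from different folds.

\begin{proposition}\label{prop:lin}
Under \textup{(B)} it holds that
\[
\sup_{(\theta,f)\in\mathcal P}n\,\E\Bigl[\Bigl(T_n-\frac1n\sum_{i=1}^n\psi(\theta(X_i),Y_i)\Bigr)^2\Bigr]\to0.
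\]
\end{proposition}

\begin{proof}
The event $\Omega_n^c$ contributes at most $Cn\PP(\Omega_n^c)\to0$. We fix a design in $\Omega_n$ and take all expectations conditionally on it. As the number of folds is fixed, it suffices to treat the sum over one fold. Let $\mathcal G$ be generated by the responses of the other folds, and write $\theta_i:=\theta(X_i)$. We decompose
\[
P_i[z_{i1},\dots,z_{iR}]-\psi(\theta_i,Y_i)=A_i+B_i,
\]
where $B_i$ is the conditional expectation of the left-hand side given $\mathcal G$.

(i) Use \eqref{polar} with $v=v_i$. By (A2) and the convexity of $\cK$, the conditional $L^2$-norm of $A_i+B_i$ given $\mathcal G$ is at most
\[
C|v_i-\theta_i|+C\sum_{r=1}^R\max_j|z_{ij}-v_i|^r.
\]
Projection onto $\cK$ does not increase the distance to $\theta_i$. Hence \eqref{smoother} gives $\E[A_i^2]\le C/m$. Given $\mathcal G$, the $A_i$ of our fold are independent and centered, so
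\[
n\,\E\Bigl[\Bigl(\frac1n\sum_iA_i\Bigr)^2\Bigr]\le\frac Cm\to0.
\]

(ii) Let $\bar P_i$ be the Taylor polynomial of degree $R$ of $\bar\psi_{\theta_i}-g(\theta_i)$ at $v_i$. The polar form is linear in the polynomial, so $B_i=\bar P_i[z_{i1},\dots,z_{iR}]$. By Lemma~\ref{lem:polar} we may now use \eqref{polar} with $v=\theta_i$. Thus $B_i$ is a fixed linear combination of terms
\begin{equation}\label{terms}
\partial^k\bar P_i(\theta_i)\prod_{u=1}^r\bigl(z_{ij_u}^{l_u}-\theta_i^{l_u}\bigr),\qquad j_1<\dots<j_r,\quad k=e_{l_1}+\dots+e_{l_r},
\end{equation}
with $0\le r\le R$. The first factor is a bounded function of $v_i$, and all factors are independent.

Suppose that $k\in\cA\cup\{0\}$. Lemma~\ref{lem:orth} and Taylor's formula yield
\[
|\partial^k\bar P_i(\theta_i)|\le C|v_i-\theta_i|^{R+1-r}.
\]
The $L^2$-norm of \eqref{terms} is then $O(m^{-(R+1)/2})$. For every other $k$ we have $r\ge2$ and $k\cdot\alpha\ge\alpha^*$. By \eqref{smoother} and independence, the term \eqref{terms} then has $L^2$-norm $O(1/m)$ and expectation $O(h^{\alpha^*})$. In view of \eqref{tuning},
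\[
|\E[B_i]|=o(n^{-1/2}),\qquad\E[B_i^2]\le C/m^2,
\]
uniformly in $i$ and over $\mathcal P$.

(iii) The variable $B_i$ depends only on responses in the cell of $X_i$. There are $n/m$ cells, they are independent, and the sum of the $B_i$ over one cell has $L^2$-norm at most $C$. Consequently,
\[
n\,\E\Bigl[\Bigl(\frac1n\sum_iB_i\Bigr)^2\Bigr]\le n\max_i|\E[B_i]|^2+\frac Cm\to0.\qedhere
\]
\end{proof}

\begin{remark}
Suppose that all exponents equal $\alpha$. If one simply inserts into $\psi$ an estimator of $\theta$ with the optimal rate $n^{-\alpha/(2\alpha+D)}$, Lemma~\ref{lem:orth} bounds the bias by the $(K+1)$th power of this rate. That bound is never $o(n^{-1/2})$, since $K\le D/(2\alpha)$. The plug-in argument thus needs orthogonality of order $K+1$, which in general has a larger variance. In \eqref{Tn} the power of the estimation error is replaced by a product of biases, and this saves the last order.
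\end{remark}

We can now state the main result of the paper.

\begin{theorem}\label{th:main}
Assume \textup{(B)}, and let the loss satisfy $w(x)\le C(1+x^2)$. Then, for each $(\theta,f)\in\mathcal P$,
\[
\sqrt n\,(T_n-\Gamma)\stackrel d\longrightarrow\mathcal N\bigl(0,\Sigma(\theta,f)\bigr),
\]
and
\begin{equation}\label{uniform}
\sup_{(\theta,f)\in\mathcal P}\Bigl|\E_{\theta,f}\bigl[w(\sqrt n\,|T_n-\Gamma|)\bigr]-\E\bigl[w(\sqrt{\Sigma(\theta,f)}\,|\xi|)\bigr]\Bigr|\to0.
\end{equation}
If $\alpha$ is not critical, then for every center $(\theta_0,f_0)$ and every $L>0$,
\begin{equation}\label{exact}
\lim_{\varepsilon\to0}\liminf_{n\to\infty}\mathcal R_n(L,\varepsilon)=\lim_{\varepsilon\to0}\limsup_{n\to\infty}\mathcal R_n(L,\varepsilon)=\E\bigl[w(\sqrt{\Sigma(\theta_0,f_0)}\,|\xi|)\bigr].
\end{equation}
If $\alpha$ is critical, then \eqref{exact} holds in the limit $L\to\infty$.
\end{theorem}

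\begin{proof}
The variables $\psi(\theta(X_i),Y_i)$ are independent, their fourth moments are bounded over $\mathcal P$, and their average has expectation $\Gamma$. The variance of $n^{-1/2}\sum_i\psi(\theta(X_i),Y_i)$ equals $\Sigma(\theta,f)$ under (R). Under (F) it is a Riemann sum, which converges to $\Sigma(\theta,f)$ uniformly over $\mathcal P$.

Take any sequence in $\mathcal P$ along which $\Sigma$ converges. Lyapunov's theorem and Proposition~\ref{prop:lin} show that $\sqrt n(T_n-\Gamma)$ is asymptotically normal with the limiting variance, and that its square is uniformly integrable. Since $\Sigma$ is bounded on $\mathcal P$, the first two assertions follow.

For small $\varepsilon$, the set $\mathcal U(L,\varepsilon)$ is contained in a fixed class $\mathcal P(\cK',L')$, on which $\Sigma$ is continuous for the supremum norm. Hence \eqref{uniform} gives the upper bound in \eqref{exact}. The lower bound is Theorem~\ref{th:lower}.
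\end{proof}

\begin{corollary}\label{cor:rootn}
Let $J$ have constant rank and let $\alpha$ be noncritical. Uniformly $\sqrt n$-consistent estimators of $\Gamma$ exist on every class $\mathcal P(\cK,L)$ if and only if $V$ is finite on $\Theta$.
\end{corollary}

\begin{proof}
Sufficiency is contained in Theorem~\ref{th:main}. If $V(\vt)=\infty$, apply Theorem~\ref{th:lower} with $\theta_0\equiv\vt$ and $w(x)=\min((x-M)^+,1)$. For every $M$ and every sequence of estimators, the maximal probability of an error larger than $Mn^{-1/2}$ then tends to one.
\end{proof}

\begin{remark}
The estimator \eqref{Tn} uses knowledge of $\alpha$, and we do not study adaptation. For critical $\alpha$ we identify the risk only as $L\to\infty$, and not for a fixed radius.
\end{remark}

\section{Estimation of the asymptotic variance}\label{sec:var}

The pilot values $v_i$ also provide standard errors. Under (F) we put $\hat\Sigma_n:=n^{-1}\sum_iV(v_i)$. Under (R) we add the empirical variance of $g(v_1),\dots,g(v_n)$. On $\Omega_n^c$ the definition is arbitrary.

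\begin{theorem}\label{th:feasible}
Assume \textup{(B)}. If $(\theta,f)\in\mathcal P$ and $\Sigma(\theta,f)>0$, then
\[
\frac{\sqrt n\,(T_n-\Gamma)}{\sqrt{\hat\Sigma_n}}\stackrel d\longrightarrow\mathcal N(0,1).
\]
\end{theorem}

\begin{proof}
The functions $V$, $g$ and $g^2$ are Lipschitz on $\cK$. By \eqref{smoother}, replacing $v_i$ by $\theta(X_i)$ changes $\hat\Sigma_n$ by $O_\PP(m^{-1/2})$. The law of large numbers under (R), or the convergence of Riemann sums under (F), gives $\hat\Sigma_n\to\Sigma(\theta,f)$ in probability. It remains to apply Theorem~\ref{th:main}.
\end{proof}

\section{Statistical applications}\label{sec:appl}

\subsection{Rough volatility}

On a filtered probability space $(\Omega,\cF,(\cF_t),\PP)$ satisfying the usual conditions, consider the $d$-dimensional process
\[
Z_t=Z_0+\int_0^t\mu_s\,ds+\int_0^tc_s^{1/2}\,dW_s,\qquad t\in[0,1],
\]
observed at the times $i/n$. Here $W$ is a Brownian motion and $\mu$ is bounded and progressively measurable. The process $c$ takes values in a known compact convex subset $\cK$ of the cone $\Theta$ of positive definite matrices. Its paths are H\"older continuous with exponent $H\in(0,1/2]$.

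We assume that the path of $c$ is $\cF_0$-measurable, which expresses that it is independent of $W$. Leverage and jumps are thus not covered. Put
\[
Y_i:=\sqrt n\,(Z_{i/n}-Z_{(i-1)/n}),\qquad\bar c_i:=n\int_{(i-1)/n}^{i/n}c_s\,ds,\qquad\Gamma:=\frac1n\sum_{i=1}^ng(\bar c_i).
\]
We apply the theory to the family $\mathcal N_d(0,\vt)$ with $S(y)=yy^\top$, design (F) and all exponents equal to $H$. Thus $K=\lfloor1/(2H)\rfloor$. The rank of $J$ is constant by Proposition~\ref{prop:pde} below.

\begin{theorem}\label{th:vol}
\textup{(i)} If $V$ is finite on $\Theta$, then $\sqrt n\,(T_n-\Gamma)$ converges stably in law to $(\int_0^1V(c_s)\,ds)^{1/2}\,\xi$, where $\xi$ is independent of $\cF$.

\textup{(ii)} In the submodel with $\mu=0$ and deterministic $c$, Theorems~\ref{th:lower} and~\ref{th:main} and Corollary~\ref{cor:rootn} hold with $c$ in the role of $\theta$.
\end{theorem}

\begin{proof}
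We begin with (ii). Extend $c$ by constants outside $[0,1]$. The moving average $x\mapsto n\int_{x-1/(2n)}^{x+1/(2n)}c_s\,ds$ takes values in $\cK$, satisfies the same H\"older bound as $c$, and equals $\bar c_i$ at $X_i$. It converges uniformly to $c$. The upper bounds therefore follow from the uniformity in Proposition~\ref{prop:lin} and in the proof of Theorem~\ref{th:main}.

Under (F), the curve \eqref{prior} enters steps (iii)--(v) of the proof of Theorem~\ref{th:lower} only through its values $\theta_0(X_i)+\delta\circ U_i$. These steps are unchanged if $\theta_0(X_i)$ is replaced by the average $\bar c_{0,i}$ of the central path $c_0$, because $\max_i|\bar c_{0,i}-c_0(X_i)|\to0$. The resulting values are the interval averages of the path
\[
c(s)=c_0(s)+\sum_i(\delta\circ U_i)\,b(ns-i+1),
\]
where $b$ is smooth, supported in $(0,1)$ and has integral one. The H\"older norm of $c-c_0$ is $O(\omega_n)=o(L_n)$. This proves (ii).

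We turn to (i). Stable convergence is preserved under an equivalent change of measure, so by Girsanov's theorem we may assume that $\mu=0$. Proposition~\ref{prop:lin}, applied conditionally on $\cF_0$, gives
\[
\sqrt n\,(T_n-\Gamma)=\sum_{i=1}^n\zeta_i^n+o_\PP(1),\qquad\zeta_i^n:=n^{-1/2}\bigl(\psi(\bar c_i,Y_i)-g(\bar c_i)\bigr).
\]
Write $\E_{i-1}$ for the conditional expectation given $\cF_{(i-1)/n}$, and $\Delta_i^n$ for the $i$th increment. The $\zeta_i^n$ are martingale differences. By \cite{JS}, Theorem~IX.7.28, the assertion follows from the conditions
\begin{gather*}
\sum_{i\le nt}\E_{i-1}[(\zeta_i^n)^2]\stackrel\PP\longrightarrow\int_0^tV(c_s)\,ds\quad(t\le1),\qquad\sum_{i\le n}\E_{i-1}[(\zeta_i^n)^4]\stackrel\PP\longrightarrow0,\\
\E_{i-1}[\zeta_i^n\Delta_i^nW]=0,\qquad\E_{i-1}[\zeta_i^n\Delta_i^nN]=0,
\end{gather*}
where $N$ is any bounded martingale orthogonal to $W$. The first two hold because $\E_{i-1}[(\zeta_i^n)^2]=V(\bar c_i)/n$ and $\E_{i-1}[(\zeta_i^n)^4]\le C/n^2$. The third holds because $\psi(\vt,\cdot)$ is even. For the fourth we argue as in \cite{PSZ}, proof of Proposition~4.2: by martingale representation, $\zeta_i^n$ is a stochastic integral with respect to $W$ over the $i$th interval, and hence it is conditionally orthogonal to $\Delta_i^nN$.
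\end{proof}

\begin{remark}
A second order Taylor expansion around $\bar c_i$ shows that
\[
\int_0^1g(c_s)\,ds-\Gamma=O(n^{-2H}).
\]
For $H>1/4$ one may therefore replace $\Gamma$ by the integral. For $H<1/4$ this is impossible for any estimator. The paths $c_s\equiv\vt$ and $c_s=\vt+n^{-H}\sin(2\pi ns)\,u$ give the data the same law, while their integrals differ by a quantity of order $n^{-2H}$ whenever $g^{(2)}(\vt)(u,u)\ne0$.
\end{remark}

For $d=1$, a Gaussian integral gives
\[
\int\frac{p_{\vt+u}\,p_{\vt+v}}{p_\vt}\,d\nu=\Bigl(1-\frac{uv}{\vt^2}\Bigr)^{-1/2}.
\]
Comparing coefficients, we find that $J$ is diagonal with $J_{kk}=(2k)!\,4^{-k}\vt^{-2k}$. This is the orthogonality of the Laguerre polynomials (see \cite{Mor}), and it proves formula \eqref{stair}.

For the quarticity $g(c)=c^2$, the efficient variance is $8\int c_s^4\,ds$ if $H>1/4$ and $\frac{32}3\int c_s^4\,ds$ if $H\le1/4$. In the second case $\psi(\vt,y)=y^4/3$. The ordinary realized quarticity, which is inefficient for semimartingale volatility \cite{JR}, is thus asymptotically minimax for $H\le1/4$. For $g(c)=\log c$ the efficient variances for $K=1,2,3$ are $2$, $8/3$ and $136/45$. As $H\to0$ they increase to $\pi^2/2=\var[\log\xi^2]$.

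\subsection{Betas and correlations}

For $d\ge2$ and $K\ge2$ the matrix $J$ is singular, and only some functionals keep the rate $\sqrt n$. We identify $g^{(r)}(\vt)$ with the tensor that has $r$ pairs of indices, is symmetric within each pair, and represents this derivative on symmetric matrices.

\begin{proposition}\label{prop:pde}
For the family $\mathcal N_d(0,\vt)$, the functions $\ell_k(\vt,\cdot)$, $1\le|k|\le K$, span the centered even polynomials of degree at most $2K$. In particular, $J$ has constant rank. If $K\ge2$, then $V$ is finite on $\Theta$ if and only if $g^{(2)}(\vt)$ is symmetric in all four indices for every $\vt\in\Theta$.
\end{proposition}

\begin{proof}
By the heat equation, the $r$th derivative of $p_\vt(y)$ in $\vt$ has the entries
\[
2^{-r}\,\partial_{y_{a_1}}\partial_{y_{b_1}}\cdots\partial_{y_{a_r}}\partial_{y_{b_r}}p_\vt(y).
\]
Each $y$-derivative of $p_\vt$ is $p_\vt$ times a polynomial whose leading term is, up to sign, the corresponding monomial in $\vt^{-1}y$. Distinct $y$-derivatives are therefore linearly independent, and the first two assertions follow.

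It also follows that the only linear relations among the entries above are the symmetries in the $2r$ indices. By Remark~\ref{rem:V}(i), $V(\vt)$ is finite exactly when $g^{(r)}(\vt)$ is fully symmetric for all $r\le K$. If $g^{(2)}$ is fully symmetric on $\Theta$, differentiation shows that any two indices of $g^{(r)}$ can be interchanged.
\end{proof}

For $d=2$ the condition reads
\[
4\,\frac{\partial^2g}{\partial c_{11}\,\partial c_{22}}=\frac{\partial^2g}{\partial c_{12}^2}.
\]
It fails for the correlation $c_{12}/\sqrt{c_{11}c_{22}}$ and for the residual variance $c_{22}-c_{12}^2/c_{11}$. Their averages $\Gamma$ cannot be estimated uniformly at rate $\sqrt n$ when $H<1/4$; apply Theorem~\ref{th:vol}(ii) with a noncritical exponent in $(H,1/4)$.

The beta $\beta(c)=c_{12}/c_{11}$ does satisfy the condition, so its average can be estimated at rate $\sqrt n$ for every $H>0$. To compute the variance, let $\mathrm{He}_j$ denote the Hermite polynomials and set
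\[
\varphi(y):=\beta(c)+\frac{y_2-\beta(c)y_1}{\sqrt{c_{11}}}\sum_{j=0}^{K-1}\frac{(-1)^j}{(2j+1)!!}\,\mathrm{He}_{2j+1}\Bigl(\frac{y_1}{\sqrt{c_{11}}}\Bigr).
\]
If $\zeta\sim\mathcal N(0,1+u)$, then $\E[\zeta\,\mathrm{He}_{2j+1}(\zeta)]=(2j+1)!!\,(1+u)u^j$. With $u=c_{11}'/c_{11}-1$ we obtain
\[
\E_{c'}[\varphi(Y)]=\beta(c)+\bigl(\beta(c')-\beta(c)\bigr)\bigl(1-(-u)^K\bigr)=\beta(c')+O(|c'-c|^{K+1}).
\]
Since $\varphi$ is an even polynomial of degree $2K$, Remark~\ref{rem:V}(ii) yields
\[
V(c)=\frac{\det c}{c_{11}^2}\sum_{j=0}^{K-1}\frac{(2j)!!}{(2j+1)!!}=\frac{\det c}{c_{11}^2}\Bigl(\frac{(2K)!!}{(2K-1)!!}-1\Bigr).
\]
At $H=0.1$ this is about $3.06$ times the classical bound.

\subsection{Regression, counts and categorical responses}

We return to the random design (R). Let first $q=1$. For the families $\mathcal N(\vt,1)$, $\mathrm{Poisson}(\vt)$ and $\mathrm{Binomial}(M,\vt)$, the integral $\int p_{\vt+u}p_{\vt+v}/p_\vt\,d\nu$ equals
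\[
e^{uv},\qquad e^{uv/\vt}\qquad\text{and}\qquad\Bigl(1+\frac{uv}{\vt(1-\vt)}\Bigr)^M,
\]
respectively. In each case $J$ is diagonal and has constant rank. For the first two families we get
\[
V(\vt)=\sum_{k=1}^K\frac{g^{(k)}(\vt)^2}{k!}\qquad\text{and}\qquad V(\vt)=\sum_{k=1}^K\frac{\vt^kg^{(k)}(\vt)^2}{k!}.
\]
Every smooth $g$ is then estimable at rate $\sqrt n$, however rough the regression function is. For the example in the Introduction, the estimator $n^{-1}\sum_iY_i^2-1$ is asymptotically minimax when $\alpha\le D/4$.

In the binomial case $J_{kk}=0$ for $k>M$. Unless $g$ is a polynomial of degree at most $M$, the function $V$ is finite on $\Theta$ if and only if
\[
\alpha>\frac D{2(M+1)}.
\]
For $M=1$ this is the familiar threshold $D/4$.

Finally, let $Y$ take finitely many values, and let $\vt$ be an affine parametrization of the open probability simplex. All higher derivatives of $p_\vt$ vanish. Hence $V$ is finite on $\Theta$ if and only if $\partial^{e_l+e_{l'}}g\equiv0$ whenever $\alpha_l+\alpha_{l'}\le D/2$, and in that case the classical information bound is attained. For two binary responses with $\vt=(\E[Y^1],\E[Y^2],\E[Y^1Y^2])$, the expected conditional covariance corresponds to $g(\vt)=\vt_3-\vt_1\vt_2$. The condition becomes $\alpha_1+\alpha_2>D/2$, which agrees with the threshold in \cite{RLTV,RTLV}.

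\section{Proofs of some technical results}\label{sec:proofs}

\subsection{Proof of (\ref{info})}\label{sec:info}

Fix the design and a cube $Q$ that contains $N_Q$ design points. If $N_Q=0$, then $s_Q=0$. Otherwise put
\[
\Phi(u):=\prod_{X_i\in Q}p_{\theta_0(X_i)+b_Q(X_i)u}(y_i),\qquad\|F\|_v^2:=\int\frac{F^2}{\Phi(v)}\,d\nu^{\otimes N_Q}.
\]
For $t=0$, the responses in $Q$ have the joint density $\bar\Phi:=\E[\Phi(\delta\circ U)]$. Moreover, $s_Q=F_Q/\bar\Phi$, where $F_Q:=\E[\pi_Q(U)\Phi(\delta\circ U)]$. Jensen's inequality gives $1/\bar\Phi\le\E[1/\Phi(\delta\circ U)]$, and hence
\begin{equation}\label{jensen}
\E_0[s_Q^2\mid\mathbf X]=\int\frac{F_Q^2}{\bar\Phi}\,d\nu^{\otimes N_Q}\le\sup_{|v|\le|\delta|}\|F_Q\|_v^2.
\end{equation}
By (A1), Leibniz's rule and the compactness of the range of $\theta_0$, we have for large $n$
\[
\|\partial^k\Phi(u)\|_v\le C^{N_Q},\qquad|k|\le K+1,\quad|u|,|v|\le|\delta|.
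\]
We apply \eqref{taylor} with the norm $\|\cdot\|_v$. After enlarging $C$, this shows that \eqref{jensen} is at most $C^{N_Q}$ for every cube.

Call $Q$ \emph{good} if it contains exactly one design point $X_i$ and $b_Q(X_i)=1$. For a good cube, \eqref{taylor} and the continuity in (A1) give the sharper bound
\[
\E_0[s_Q^2\mid\mathbf X]\le a(x_Q)^\top J(\theta_0(X_i))\,a(x_Q)+o(1)=\bigl(a^\top J(\theta_0)a\bigr)(X_i)+o(1),
\]
uniformly in $Q$. By \eqref{aJa}, the good cubes contribute at most $\sigma^2-\tau^2+o_\PP(1)$ to $I_n$.

Under (F) every cube is good. Under (R), the expected number of design points $X_i\in Q$ with $b_Q(X_i)\ne1$, summed over $Q$, is $O(n\eta_n)$. Furthermore, $\PP(N_Q=r)\le(Cn\rho_n^D)^r/r!$. The expected contribution of the remaining cubes to $I_n$ is thus bounded by
\[
C\eta_n+\frac1{n\rho_n^D}\sum_{r\ge2}\frac{(Cn\rho_n^D)^r}{r!}=O(\eta_n+n\rho_n^D)\to0.
\]
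This proves \eqref{info}.\qed

\subsection{Proof of (\ref{smoother})}\label{sec:smoother}

For $x$ in a given cell, let $\mathbf p(x)$ be the vector of monomials of degree at most $\lceil\max_l\alpha_l\rceil-1$, in the coordinates that map the cell onto $[0,1]^D$. For a given fold put
\[
\mathbf G:=\frac1m\sum_j\mathbf p(X_j)\mathbf p(X_j)^\top,
\]
where the sum runs over the design points of this fold in the cell. Let $\Omega_n$ be the event that, for all cells and folds, the eigenvalues of $\mathbf G$ lie in $[C_0^{-1},C_0]$. Here $C_0$ is a sufficiently large constant that depends only on $L$, $R$, $D$ and $\alpha$.

Under (F), $\mathbf G=1/(R+2)+O(1/m)$ is a scalar. Then $C_0$ can be chosen independently of $L$, and $\Omega_n$ is certain for large $n$. Under (R), the bounds $L^{-1}\le f\le L$ imply that the eigenvalues of $\E[\mathbf G]$ are bounded away from zero and infinity. Each entry of $m\mathbf G$ is a sum of independent bounded variables with total variance $O(m)$. Bernstein's inequality and a union bound give $\PP(\Omega_n^c)\le Cne^{-m/C}$.

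On $\Omega_n$ each cell contains at most $Cm$ design points, since $\mathbf p$ includes the constant monomial. The least squares fit is
\[
\hat\theta_s(x)=\sum_j\kappa_j(x)S(Y_j),\qquad\kappa_j(x):=\frac1m\,\mathbf p(x)^\top\mathbf G^{-1}\mathbf p(X_j).
\]
The weights satisfy $\sum_j|\kappa_j(x)|\le C$ and $\sum_j\kappa_j(x)^2\le C/m$, and they reproduce the polynomials of the chosen degree. On the cell, $\theta^l$ differs from such a polynomial by at most $Ch^{\alpha_l}$. As $\E[S(Y_j)\mid\mathbf X]=\theta(X_j)$, the first bound in \eqref{smoother} follows.

By (A2) and the Marcinkiewicz--Zygmund inequality, the conditional $L^r$-norm of the centered part of $\hat\theta_s(x)$ is at most $C_r(\sum_j\kappa_j(x)^2)^{1/2}\le C_rm^{-1/2}$. The bias is $o(m^{-1/2})$ by \eqref{tuning}, which gives the second bound.\qed

\end{document}
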